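# Every rational self-affine tile tiles periodically

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rossi, Steiner and Thuswaldner proved that every rational self-affine tile gives a multiple lattice tiling of its representation space. We prove that it gives a periodic tiling of multiplicity one, and a lattice tiling if the digit set is standard. There is no restriction on the dimension or the characteristic polynomial. For integer matrices this proves the conjecture of Lagarias and Wang that every integral self-affine tile in $\mathbb R^n$ tiles periodically, previously known for $n\le2$.

## 1. Introduction

Let $V=\mathbb Q^n$ and $\Lambda=\mathbb Z^n$, and let $A\in GL(V)$ be expanding, that is, all its eigenvalues have modulus greater than 1. Put
$$M=\sum_{j\ge0}A^j\Lambda,\qquad M^-=\sum_{j\ge0}A^{-j}\Lambda,\qquad a=[M:AM].$$
The representation space of [RST] is the locally compact group
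$$\mathbb K=\mathbb R^n\times\varprojlim_k\,(M+M^-)/A^{-k}M^-,$$
with Haar measure $\mu$. We embed $M$ diagonally. For an integer matrix, $M=\mathbb Z^n$ and $\mathbb K=\mathbb R^n$.

A *digit set* is a set $D\subset M$ with $|D|=a$. It is *standard* if it is a complete residue system of $M/AM$. The compact set
$$F=\Big\{\sum_{j\ge1}A^{-j}d_j:\ d_j\in D\Big\}\subset\mathbb K$$
satisfies $AF=F+D$. It is a *rational self-affine tile* if $\mu(F)>0$, and an *integral* one if $A$ is also an integer matrix.

A set $T\subset M$ is a *tiling set* if $\sum_{t\in T}1_F(y-t)=1$ for almost every $y$. It is *periodic* if it is invariant under a finite-index subgroup of $M$. Such subgroups are lattices in $\mathbb K$.

### Previous results

- Rossi, Steiner and Thuswaldner [RST] proved that $F+M$ is always a multiple tiling. They also obtained a tiling with no periodicity claim.
- Steiner and Thuswaldner [ST] obtained a lattice tiling when $D$ is standard and the characteristic polynomial of $A$ is irreducible. They deferred the reducible case.
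- Lagarias and Wang [LW2] obtained a lattice tiling when $A$ is integral and $D$ is standard. They conjectured that every integral self-affine tile has a periodic tiling set in $\mathbb Z^n$ ([LW1, Conjecture 1.1], as stated in [AH]).
- An and He [AH] recently proved this conjecture for $n=2$; the case $n=1$ is classical. For integral $A$ in any dimension, they characterized the digit sets of tiles and obtained a periodic self-replicating *multiple* tiling.

General translational tiles need not tile periodically [GT], and a counterexample in dimension three has been announced [O].

### New results

**Theorem A.** *Every rational self-affine tile has a periodic tiling set $T\subset M$. If $D$ is standard, $T$ can be chosen to be a finite-index subgroup of $M$.*

In particular, the Lagarias–Wang conjecture holds in every dimension. A lattice cannot be required for nonstandard digits: $A=4$ and $D=\{0,1,8,9\}$ give $F=[0,1]\cup[2,3]$.

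Theorem A follows from a structure theorem. Write
$$D_J=D+AD+\dots+A^{J-1}D,\qquad \Delta=\bigcup_{J\ge1}(D_J-D_J),$$
where the union is increasing. For a subspace $W\subset V$ put $M_W=M\cap W$. A *$W$-fibre* of $D$ is a nonempty intersection of $D$ with a coset of $W$. Call $W$ *fibring* if $AW=W$ and every $W$-fibre has exactly $[M_W:AM_W]$ elements.

**Theorem B.** *Let $F$ be a rational self-affine tile with $n\ge1$. Put*
$$L=\{v\in M:\ |D_J\,\triangle\,(D_J+v)|=o(a^J)\},$$
*and let $U$ be the span of $L$ over $\mathbb Q$. Then $U$ is nonzero and fibring, $L$ is a finite-index subgroup of $M_U$, and $AL\subset L$. If $D$ is standard, then $L=\Delta\cap U$.*

We also obtain three further statements. The symbol $\oplus$ means that all sums are distinct.

**Theorem C.** *Let $D$ be a digit set.*

1. *Suppose that $\mu(F)>0$, $0\in D$, and $A$ has irreducible characteristic polynomial. Let $M'$ be the $\mathbb Z[A]$-module generated by $D$. For large $k$, the set $T=D_k+A^kM'$ is a periodic tiling set and $T=D\oplus AT$.*
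2. *$M$ is a tiling set if and only if $D$ is standard and there is no pair $(W,H)$ of the following kind: $W$ is fibring, $H$ is a proper subgroup of $M_W$ with $AH\subset H$, and each $W$-fibre lies in a coset of $H$.*
3. *$\mu(F)>0$ if and only if, for some $k$, there is a nonempty union $R\subset M$ of cosets of $A^kM$ with $R=D\oplus AR$.*

Part 1 extends the tiling theorem of [ST] to nonstandard digits. Part 2 determines when the multiple tiling of [RST] has multiplicity one; the obstruction corresponds to the quasi-product form of [LW2]. Part 3 is the rational counterpart of the digit criterion in [AH].

### Method

We study the polynomials that annihilate $1_{D_J}$ outside $o(a^J)$ points. Their common zero set turns out to be a finite union of torsion cosets. Gauss's lemma and a counting argument then show that the directions attached to these cosets are fibring for a power of $A$.

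Invariant zero sets were used for standard digits by Gröchenig and Haas [GH] and in [LW2], which also uses fibring over invariant subspaces. Lemma 4.2 adapts the dilation argument of Kari and Szabados [KS], which goes back to Tijdeman and Szegedy. The slices $P_y$ below, and algebraic zero sets, also appear in [AH]. We do not use the tiling theorems of [LW2], [ST] or [AH].

## 2. Preliminaries

### The space, powers and quotients

The map $A$ is an automorphism of $\mathbb K$, and $A^{-j}\to0$ uniformly on compact sets. The subgroup $M$ is discrete and cocompact [RST, §4.1]. If the second factor of $\mathbb K$ is trivial, then $M=M\cap M^-$, which is shown there to be a lattice in $\mathbb R^n$.

Fix a relatively compact Borel fundamental domain $\Omega$ for $M$. Since $A\Omega$ is a fundamental domain for $AM$, the map $A$ multiplies $\mu$ by $a$.

Let $H\subset V$ be a subgroup with $AH\subset H$. Then $AH\supset cH$ for some integer $c\ge1$, so $a(H):=[H:AH]$ is finite. If $W'\subset W$ are $A$-invariant subspaces, then $A$ is injective on $M_W/M_{W'}$, and hence
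$$a(M_W)=a(M_{W'})\,a(M_W/M_{W'}).\tag{1}$$

After a change of basis, any finitely generated subgroup spanning $V$ can serve as $\Lambda$. This allows two operations.

*Powers.* Replacing $(\Lambda,A,D)$ by $(\Lambda+\dots+A^{N-1}\Lambda,\ A^N,\ D_N)$ leaves $M$, $\mathbb K$ and $F$ unchanged.

*Quotients.* For a subspace $W$, write $\pi:V\to V/W$ for the projection, and denote images by bars. If $AW=W$, then $(\bar\Lambda,\bar A)$ has module $\bar M=\pi M$ and a representation space $\bar{\mathbb K}$. The map $\pi$ extends to a continuous homomorphism $\mathbb K\to\bar{\mathbb K}$. It is surjective, since Laurent series in $\bar A^{-1}$ with coefficients in $\bar\Lambda$ lift term by term. Therefore preimages of Haar null sets are null.

### Two algebraic lemmas

**Lemma 2.1.** *Let $H$ be a finitely generated subgroup spanning a rational vector space $W$, and let $B\in GL(W)$. There is an integer $k\ge1$ such that $kB^iH\subset H+B^lH$ whenever $0\le i\le l$.*

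*Proof.* Inclusion can be checked after tensoring with $\mathbb Z_p$ for each prime $p$. For all but finitely many $p$, the map $B$ preserves $H_p=H\otimes\mathbb Z_p$, and no factor of $p$ is needed in $k$.

For any other $p$, split $W\otimes\mathbb Q_p=W^+\oplus W^-$ according to whether the eigenvalues have $p$-adic absolute value $>1$ or $\le1$. By Cayley–Hamilton, the nonnegative powers of $B|_{W^-}$ and $B^{-1}|_{W^+}$ are bounded. For $h=h^++h^-\in H_p$ we get
$$B^ih=B^ih^-+B^l(B^{i-l}h^+)\in p^{-e}(H_p+B^lH_p),$$
with $e$ independent of $h,i,l$. ∎

**Lemma 2.2.** *Let $W\subset V$ be any subspace, and let $H\subset M_W$ be a subgroup spanning $W$. Only finitely many finite-order characters of $M_W$ are trivial on $H$.*

*Proof.* Choose positive integers $c,k$ with $M\subset\mathbb Z[1/c]\Lambda$ and $k(\Lambda\cap W)\subset H$. Then $M_W/H$ is a subquotient of $\mathbb Z[1/c]\Lambda/k\Lambda$. The latter is a finite sum of finite groups and Prüfer groups, so it satisfies the descending chain condition. Thus $M_W/H$ has a smallest finite-index subgroup, and every finite-order character is trivial on that subgroup. ∎

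### Digits and fibres

From now on we assume $\mu(F)>0$, except in the last paragraph of Section 7.

Comparing measures in $A^JF=F+D_J$ shows that the $a^J$ expansions defining $D_J$ are distinct, and that
$$\mu(F\cap(F+e))=0\qquad(e\in\Delta\setminus\{0\}).\tag{2}$$
Let $\kappa$ be the largest number of elements of $D_J$ in one coset of $A^JM$, over all $J$. Since $A^{-J}(D_J-D_J)\subset F-F$, we have $\kappa\le|M\cap(F-F)|<\infty$. If $D$ is standard, then $\kappa=1$.

**Lemma 2.3.** *If $H\subset M$ is a subgroup with $AH\subset H$, then each coset of $H$ contains at most $a(H)$ digits.*

*Proof.* Let $E$ be the set of digits in the coset. The set $E+AE+\dots+A^{J-1}E\subset D_J$ has $|E|^J$ elements and lies in one coset of $H$. That coset is a union of $a(H)^J$ cosets of $A^JH\subset A^JM$. So $|E|^J\le\kappa\,a(H)^J$ for every $J$. ∎

By (1) and Lemma 2.3, an invariant subspace $W$ is fibring if and only if $|\bar D|\le a(\bar M)$, and then equality holds. In that case $\bar D$ is a digit set for $\bar A$. Its attractor $\bar F=\pi F$ has positive measure because $F\subset\pi^{-1}\bar F$, so it is again a rational self-affine tile. Applying (2) to $\bar F$ gives, for fibring $W$ and almost every $y\in\mathbb K$,
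$$\pi y\in\bar F\ \Longrightarrow\ \pi y\notin\bar F+e\quad\text{for all }e\in\bar\Delta\setminus\{0\}.\tag{3}$$

**Lemma 2.4.** *(i) The intersection of two fibring subspaces is fibring.*

*(ii) An $A$-invariant subspace is fibring for $(A,D)$ if and only if it is fibring for $(A^N,D_N)$.*

*Proof.* (i) Let $W_1,W_2$ be fibring, put $W_0=W_1\cap W_2$, and let $\pi$ be the projection modulo $W_2$. Let $E$ be a $W_1$-fibre. The set $\pi E\subset\bar D$ lies in a coset of $\pi M_{W_1}\cong M_{W_1}/M_{W_0}$. Lemma 2.3 for the quotient tile, together with (1), gives
$$|\pi E|\le a(M_{W_1})/a(M_{W_0})=|E|/a(M_{W_0}).$$
Now $E$ is the union of $|\pi E|$ many $W_0$-fibres, each of size at most $a(M_{W_0})$. So they all have exactly that size.

(ii) One direction follows from $|\bar D_N|\le|\bar D|^N$. For the other, let $W$ be the subspace, and regard $\sum_{d\in D}x^{\pi d}$ as a Laurent polynomial. Its coefficients are the fibre sizes; let $g$ be their greatest common divisor. By Gauss's lemma,
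$$\sum_{d\in D_N}x^{\pi d}=\prod_{j<N}\sum_{d\in D}x^{\bar A^j\pi d}$$
has content $g^N$. If all its nonzero coefficients equal $a(M_W)^N$, then $g=a(M_W)$. Lemma 2.3 finishes the proof. ∎

## 3. Asymptotic annihilators

We call the elements $f=\sum_v f_vx^v$ of the group ring $\mathbb C[M]$ *polynomials*. Write $\|f\|_0=|\operatorname{supp}f|$. For a function $h$ on $M$, put $(f*h)(z)=\sum_vf_vh(z-v)$. Define
$$m_J=\sum_{d\in D_J}x^d=\prod_{j<J}\sum_{d\in D}x^{A^jd},\qquad \delta(f)=\lim_{J\to\infty}a^{-J}\|fm_J\|_0.$$
The limit exists because the sequence is nonincreasing. The set
$$I=\{f:\delta(f)=0\}$$
is an ideal, and it is unchanged on passing to $(A^N,D_N)$. Note that $L=\{v:x^v-1\in I\}$.

The ideal $I$ is spanned by $I_{\mathbb Z}=I\cap\mathbb Z[M]$. Indeed, write $f=\sum c_if_i$ with $f_i\in\mathbb Z[M]$ and the $c_i$ linearly independent over $\mathbb Q$. Then $\operatorname{supp}(f_im_J)\subset\operatorname{supp}(fm_J)$.

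For $y\in\mathbb K$, define the finite set $P_y=\{z\in M:y+z\in F\}$ and the polynomial $p_y=\sum_{z\in P_y}x^z$.

**Lemma 3.1.** *For almost every $y$, we have $P_y\ne\emptyset$ and $(x^v-1)p_y\in I$ for all $v\in M$.*

*Proof.* For $u\in\mathbb K$, continuity of translation in $L^1$ gives
$$\varepsilon_J(u):=a^{-J}\mu\big(A^JF\,\triangle\,(A^JF+u)\big)=\mu\big(F\,\triangle\,(F+A^{-J}u)\big)\to0.$$
By (2), for almost every $y$ the coefficient of $x^z$ in $p_ym_J$ is $1_{A^JF}(y+z)$. Hence
$$\int_\Omega\delta\big((x^v-1)p_y\big)\,d\mu\le a^{-J}\int_\Omega\|(x^v-1)p_ym_J\|_0\,d\mu=\varepsilon_J(v),$$
which proves the second assertion.

Also $a^J|P_y|=\sum_z1_{A^JF}(y+z)$ almost everywhere, so $\int_\Omega\big||P_{y-u}|-|P_y|\big|\,d\mu\le\varepsilon_J(u)$. Thus $y\mapsto|P_y|$ is a translation-invariant element of $L^1(\mathbb K/M)$, hence constant. Its integral is $\mu(F)>0$. ∎

**Lemma 3.2.** *There is a tiling set $S$ with $0\in S\subset\Delta$ and $f*1_S=0$ for all $f\in I$. In particular, $S+L=S$.*

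*Proof.* Enumerate $I_{\mathbb Z}=\{f_1,f_2,\dots\}$. Given $k$, for large $J$ some $d\in D_J$ lies outside the supports of $f_1m_J,\dots,f_km_J$. Then $S_k=D_J-d$ contains $0$, and $(f_i*1_{S_k})(0)=0$ for $i\le k$.

Let $1_S$ be a pointwise subsequential limit of $1_{S_k}$. Then $0\in S$ and $S-S\subset\Delta$. Since $I_{\mathbb Z}$ is closed under multiplication by monomials and spans $I$, we get $f*1_S=0$ for all $f\in I$.

By Lemma 3.1, for almost every $y$ the function $p_y*1_S$ is a positive constant. Its value at $0$ is $\sum_{s\in S}1_F(y-s)$. By (2), this sum is at most 1 almost everywhere. ∎

**Lemma 3.3.** *If $W\ne0$ is fibring, then $I$ contains a nonzero polynomial supported in $M_W$.*

*Proof.* Fix $0\ne v\in M_W$. Choose $y\in F$ satisfying (3) and Lemma 3.1. Let $q$ be the part of $p_y$ supported in $M_W$. It is nonzero because $0\in P_y$.

If $z\in P_y\setminus M_W$, then $\pi z\notin\bar\Delta$ by (3), so $\pi z+\bar D_J$ is disjoint from $\bar D_J$. Therefore $(x^v-1)qm_J$ and $(x^v-1)(p_y-q)m_J$ have disjoint supports. It follows that $\delta((x^v-1)q)\le\delta((x^v-1)p_y)=0$. ∎

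## 4. The zero set of $I$

### A Riesz product

Let $\widehat M$ be the compact group of characters of $M$, with Haar probability measure $d\xi$. Evaluate polynomials by $f(\xi)=\sum f_v\xi(v)$. The map $\tau\xi=\xi\circ A$ is a surjective endomorphism of $\widehat M$ with kernel of order $a$. Put
$$X=\{\xi\in\widehat M:\ f(\xi)=0\text{ for all }f\in I\}.$$

The probability measures $\sigma_J=a^{-J}|m_J|^2d\xi$ have Fourier coefficients $1-\frac12a^{-J}\|(x^v-1)m_J\|_0$. These converge, so $\sigma_J$ converges weakly to a probability measure $\sigma$. By Parseval's identity,
$$\int|f|^2d\sigma=\lim_J a^{-J}\sum_v|(fm_J)_v|^2.$$
The coefficients of $fm_J$ lie in the finite set of subset sums of the coefficients of $f$. Therefore
$$f\in I\iff f=0\quad\sigma\text{-almost everywhere}.\tag{4}$$
In particular $X\supset\operatorname{supp}\sigma$. Call a set *algebraic* if it is the common zero set of a family of polynomials. By (4), *every algebraic set of full $\sigma$-measure contains $X$.*

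For a polynomial $G$, the function
$$\xi\mapsto\sum_{\tau^J\eta=\xi}G(\eta)=a^J\sum_{z\in M}G_{A^Jz}\,\xi(z)$$
is again a polynomial. Use $m_{J+K}=m_J\cdot(m_K\circ\tau^J)$ in the definition of $\sigma_{J+K}$, and let $K\to\infty$. This gives
$$\int g\,d\sigma=a^{-2J}\int\sum_{\tau^J\eta=\xi}g(\eta)\,|m_J(\eta)|^2\,d\sigma(\xi)\tag{5}$$
for polynomials $g$. Both sides define finite measures, so (5) holds for all bounded Borel $g$.

If $\tau^J\eta_0=\xi$, then Parseval's identity on $M/A^JM$ and the Cauchy–Schwarz inequality give
$$\sum_{\tau^J\eta=\xi}|m_J(\eta)|^2=a^J\sum_{r\in M/A^JM}\Big|\sum_{d\in D_J\cap r}\eta_0(d)\Big|^2\le\kappa a^{2J}.$$
Hence, for Borel sets $Y$ and all $J$,
$$\sigma(\tau^{-J}Y)\le\kappa\,\sigma(Y).\tag{6}$$

**Lemma 4.1.** *We have $\tau X\subset X$. If $\tau^J\eta\in X$, then $f(\eta)m_J(\eta)=0$ for all $f\in I$.*

*Proof.* Let $f\in I$. By (4) and (6), $f\circ\tau\in I$, which gives the first claim. By (5) with $g=|f|^2$, the polynomial $\xi\mapsto\sum_{\tau^J\eta=\xi}|f(\eta)m_J(\eta)|^2$ vanishes $\sigma$-almost everywhere. So it vanishes on $X$. ∎

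**Lemma 4.2.** *Let $f\in I_{\mathbb Z}$ and $Q=(\sum_v|f_v|)!$. For all $\xi\in X$ and $\zeta\in\mathbb C$,*
$$\sum_{v:\ \xi(v)^Q=\zeta}f_v\,\xi(v)=0.$$

*Proof.* Put $f^{[r]}=\sum f_vx^{rv}$, and let $p>\sum|f_v|$ be prime. Then $f^{[p]}m_J\equiv f^pm_J\pmod p$, and the coefficients on the left have absolute value less than $p$. Hence $\operatorname{supp}(f^{[p]}m_J)\subset\operatorname{supp}(f^pm_J)$, so $f^{[p]}\in I$.

Dilation preserves $\sum|f_v|$, so iterating gives $f^{[1+lQ]}\in I$ for all $l\ge0$. Evaluating at $\xi$ gives
$$\sum_\zeta\zeta^l\sum_{\xi(v)^Q=\zeta}f_v\xi(v)=0\qquad(l\ge0).$$
The claim follows from the Vandermonde determinant. ∎

### Almost every character is tame

Let $W(\xi)$ be the span of $\ker\xi$. Call $\xi$ *tame* if its restriction to $M_{W(\xi)}$ has finite order. For integral $A$ every character is tame, so the next lemma is needed only for nonintegral $A$.

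**Lemma 4.3.** *$\sigma$-almost every character is tame.*

*Proof.* The Borel map $\phi(\xi)=\Lambda\cap\ker\xi$ takes countably many values, and $\phi(\xi)$ spans $W(\xi)$. Given $\varepsilon>0$, choose a finite set $\mathcal H$ of values with $\sigma(\phi\notin\mathcal H)<\varepsilon$. By (6) and Fatou's lemma,
$$\sigma\{\xi:\ \phi(\tau^j\xi)\notin\mathcal H\text{ for all large }j\}\le\kappa\varepsilon.$$
So for almost every $\xi$ there are a group $H_0$ and indices $j_0<j_1<\cdots$ with $\phi(\tau^{j_i}\xi)=H_0$ for all $i$.

Fix such a $\xi$ and put $W=W(\xi)$. Since $W(\tau^j\xi)=A^{-j}W$, each group $A^{j_i}H_0$ spans $W$, and $\xi$ is trivial on it. Thus $A^{j_i-j_0}W=W$. Let $N\ge1$ be least with $A^NW=W$; it divides every $j_i-j_0$. Put $B=A^N$ and $H=A^{j_0}H_0$.

Then $\xi$ is trivial on $H+B^lH$ for arbitrarily large $l$. By Lemma 2.1, it is trivial on $k\,\mathbb Z[B]H$ for some $k\ge1$. The module $M$ is finitely generated over the Noetherian ring $\mathbb Z[B]$, and hence so is $M_W$. Therefore $k'M_W\subset\mathbb Z[B]H$ for some $k'\ge1$, and $\xi^{kk'}$ is trivial on $M_W$. ∎

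### Flats

For a subspace $W\subset V$ and a finite-order character $\chi$ of $M_W$, define the *flat*
$$C(W,\chi)=\{\xi\in\widehat M:\ \xi|_{M_W}=\chi\}.$$
It is the zero set of the polynomials $x^w-\chi(w)$, $w\in M_W$. So finite unions of flats are algebraic.

The group of roots of unity is divisible, so this flat contains a character $\xi_0$ whose values are all roots of unity. The flat consists of the characters $\xi_0\cdot(\theta\circ\pi)$, where $\theta$ is a character of $\bar M=M/M_W$. Consider the ring homomorphism
$$\rho:\mathbb C[M]\to\mathbb C[\bar M],\qquad\rho(x^v)=\xi_0(v)x^{\pi v}.\tag{7}$$
We have $f(\xi_0\cdot(\theta\circ\pi))=\rho(f)(\theta)$, so $f$ vanishes on the flat if and only if $\rho(f)=0$. Since $\bar M$ is torsion-free, $\mathbb C[\bar M]$ is a domain. We use the following facts.

- **(F1)** If a product of polynomials vanishes on a flat, then one factor does. Consequently, a flat contained in a finite union of flats is contained in one of them.
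- **(F2)** If $C(W,\chi)\subsetneq C(W',\chi')$, then $W'\subsetneq W$. Indeed, the function $x^v$ is constant on $C(W,\chi)$ exactly when $v\in W$.
- **(F3)** $\tau C(W,\chi)=C(A^{-1}W,\chi\circ A)$. Surjectivity holds because $A$ induces an injection $M/M_{A^{-1}W}\to M/M_W$. Also, $\tau^{-1}C(W,\chi)$ is a finite union of flats $C(AW,\chi')$, each mapped onto $C(W,\chi)$, because $AM_W$ has finite index in $M_{AW}$.
- **(F4)** If $C$ is a flat with $\tau^JC\subset X$, then either $C\subset X$ or $m_J$ vanishes on $C$. This follows from Lemma 4.1 and (F1).

**Proposition 4.4.** *The set $X$ is a finite union of flats. Call the maximal flats in $X$ its components. There are finitely many components, each has positive $\sigma$-measure, and $\tau$ maps each onto a component.*

*Proof.* We first prove the following by descending induction on $\dim W$: for every flat $C=C(W,\chi)$, the tame points of $X\cap C$ are covered by finitely many flats contained in $X$.

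This is clear if $C\subset X$. Otherwise choose $f\in I_{\mathbb Z}$ that does not vanish identically on $C$, and take $Q$ from Lemma 4.2. Let $\xi\in X\cap C$. If every set $\{v\in\operatorname{supp}f:\xi(v)^Q=\zeta\}$ lay in a single coset of $W$, then Lemma 4.2 would make $f$ vanish on $C$. So $\xi(Qu)=1$ for some $u$ in the finite set
$$(\operatorname{supp}f-\operatorname{supp}f)\setminus W.$$
For $W=V$ this shows that $X\cap C$ is empty, which starts the induction.

Put $W'=W+\mathbb Qu$. The character $\xi$ is trivial on $\ker\chi+\mathbb ZQu$, which spans $W'$. If $\xi$ is tame, its restriction to $M_{W'}$ therefore has finite order. By Lemma 2.2, this restriction has finitely many possibilities. So the tame points of $X\cap C$ lie in finitely many flats $C(W',\chi')$ with $\dim W'>\dim W$, and the induction hypothesis applies.

Now take $W=0$. By Lemma 4.3 we obtain a finite union of flats inside $X$ that has full measure. It is algebraic, so it equals $X$. By (F1), there are finitely many components, and every flat in $X$ lies in one. If a component were null, the union of the others would have full measure and so contain $X$, contradicting (F1).

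Finally, let $C$ be a component and let $C''$ be a component containing $\tau C$. By (F1) and (F3), there is a flat $C'\supset C$ with $\tau C'=C''$. Since $\sigma(C)>0$, formula (5) shows that $m_1$ does not vanish identically on $C$. So $C'\subset X$ by (F4). Hence $C'=C$ and $\tau C=C''$. ∎

## 5. A fixed component gives a fibring subspace

**Proposition 5.1.** *Let $C=C(W,\chi)$ be a component with $\tau C=C$. Then $W$ is fibring, and $\chi=1$ on $(D-D)\cap W$.*

*Proof.* By (F3), $AW=W$ and $\chi\circ A=\chi$. Put $b=a(M_W)$ and $\bar a=a(\bar M)$, so that $a=b\bar a$. In each $W$-fibre $E$ choose an element $d_E$, and put
$$c_E=\sum_{d\in E}\chi(d-d_E).$$
With $\rho$ as in (7),
$$\rho(m_J)=\prod_{j<J}\ \sum_E\xi_0(A^jd_E)\,c_E\,x^{\bar A^j\pi d_E}.\tag{8}$$
Within each factor the exponents are distinct.

**Step 1: twisted digit counts are periodic.** Let $\psi$ be a character of $M_W$ that is trivial on $A^JM_W$ for some $J$. Then $\tau^JC(W,\chi\psi)=C$.

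If $C(W,\chi\psi)\subset X$, then it is a component. Indeed, a component $C(W',\chi')$ containing it is mapped by $\tau^J$ onto $C$, so $\dim W'=\dim W$, and (F2) applies. Thus, over all $J$, only finitely many such $\psi$ satisfy $C(W,\chi\psi)\subset X$. Choose $k\ge1$ such that all of them are trivial on $A^kM_W$.

For $J\ge k$ and $v\in M$, define a function on the finite group $M_W/A^JM_W$ by
$$h_{J,v}(r)=\sum_{w\in r,\ v+w\in D_J}\chi(w).$$
Let $\psi$ be a character of this group that is nontrivial on $A^kM_W$. By (F4), $m_J$ vanishes on $C(W,\chi\psi)$. By the criterion following (7), this gives
$$\sum_rh_{J,v}(r)\psi(r)=0\qquad\text{for every }v\in M.$$
By Fourier inversion, $h_{J,v}$ is constant on the cosets of $A^kM_W/A^JM_W$.

**Step 2: if $c_E\neq0$, then $|E|=b$ and $\chi=1$ on $E-E$.** The coefficient of $x^{\pi v}$ in $\rho(m_J)$ is $\xi_0(v)\sum_rh_{J,v}(r)$. By Step 1, it equals $b^{J-k}$ times an algebraic integer.

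Let $|\cdot|_*$ be any non-archimedean absolute value on $\overline{\mathbb Q}$. By Gauss's lemma, the largest absolute value of a coefficient is multiplicative on Laurent polynomials. Roots of unity have absolute value 1, so (8) gives
$$\big(\max_E|c_E|_*\big)^J\le|b|_*^{\,J-k}.$$
Letting $J\to\infty$ gives $|c_E|_*\le|b|_*$. As this holds for every such absolute value, $c_E/b$ is an algebraic integer.

If $c_E\ne0$, some Galois conjugate of $c_E$ therefore has complex modulus at least $b$. That conjugate is a sum of $|E|$ roots of unity, and $|E|\le b$ by Lemma 2.3. So $|E|=b$ and these roots of unity are all equal.

**Step 3: at least $\bar a$ fibres have $c_E\ne0$.** Let $s$ be the number of such fibres. By (8), $\|\rho(m_J)\|_0\le s^J$.

Let $\xi\in C$, and choose $\eta_0\in C$ with $\tau^J\eta_0=\xi$. The solutions $\eta\in C$ of $\tau^J\eta=\xi$ are the characters $\eta_0\cdot(\theta\circ\pi)$, where $\theta$ is a character of $\bar M/\bar A^J\bar M$. By Parseval's identity,
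$$\sum_{\eta\in C,\ \tau^J\eta=\xi}|m_J(\eta)|^2=\bar a^J\sum_{r\in\bar M/\bar A^J\bar M}|\beta_r|^2,\qquad\beta_r=\sum_{d\in D_J,\ \pi d\in r}\eta_0(d).$$
The preimage of $r$ in $M$ consists of $b^J$ cosets of $A^JM$, so $|\beta_r|\le\kappa b^J$. The character $\eta_0/\xi_0$ factors through $\pi$, so $\beta_r=0$ unless $r$ meets $\operatorname{supp}\rho(m_J)$.

Apply (5) with $g=1_C$. The inner sum vanishes for $\xi\notin C$, and we get
$$0<\sigma(C)\le a^{-2J}\,\bar a^J\,s^J\,\kappa^2b^{2J}=\kappa^2(s/\bar a)^J$$
for every $J$. Hence $s\ge\bar a$.

By Step 2, these $s$ fibres contain $sb\ge a$ digits, so they exhaust $D$. Both assertions follow. ∎

## 6. Proofs of Theorems B and A

### Proof of Theorem B

Let $C_i=C(W_i,\chi_i)$, $1\le i\le t$, be the components of $X$. The polynomial $x^v-1$ vanishes on $C_i$ exactly when $v\in\ker\chi_i$. Hence
$$L=\bigcap_i\ker\chi_i,\qquad U=\bigcap_iW_i,\qquad[M_U:L]<\infty.$$
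From $\tau X\subset X$ we get $AL\subset L$, and so $AU=U$.

By Proposition 4.4 and (F3), $A^{-1}$ maps the finite set $\{W_1,\dots,W_t\}$ injectively into itself. So we can choose $N\geq1$ such that $A^NW_i=W_i$ and $\tau^{2N}C_i=\tau^NC_i$ for all $i$. Then $\tau^NC_i$ is a $\tau^N$-fixed component with subspace $W_i$. By Proposition 5.1 applied to $(A^N,D_N)$, every $W_i$ is fibring for that system.

Put $U_0=V$ and $U_i=U_{i-1}\cap W_i$. By Lemma 2.4(i), all $U_i$ are fibring for $(A^N,D_N)$. We show by induction that they are nonzero.

Suppose $U_{i-1}\ne0$. Lemma 3.3 gives a nonzero $f\in I$ supported in $U_{i-1}$. If $U_i=0$, then the projection modulo $W_i$ is injective on $\operatorname{supp}f$. Then $\rho(f)\ne0$ for the flat $C_i$, contradicting $C_i\subset X$.

So $U=U_t$ is nonzero. By Lemma 2.4(ii), it is fibring for $(A,D)$.

Now let $D$ be standard, so that $\kappa=1$. The set $X'=\tau^NX$ is the union of the $\tau^N$-fixed components. By (6), $\sigma(X')\ge\sigma(\tau^{-N}X')=1$, so $X'=X$. Thus every component is fixed by $\tau^N$.

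Applying Proposition 5.1 to $(A^{NJ},D_{NJ})$ for all $J$ shows that $\chi_i=1$ on $\Delta\cap W_i$. Hence $\Delta\cap U\subset L$. Conversely, $L\subset S\subset\Delta$ by Lemma 3.2. ∎

### Proof of Theorem A

We use induction on $n$. For $n=0$ the space is a point and $T=\{0\}$ works.

Let $n\ge1$. Take $U,L$ from Theorem B and $S$ from Lemma 3.2, and let $\pi$ be the projection modulo $U$. Put $T_0=S\cap U$, so that $T_0+L=T_0$. We claim that
$$\sum_{t\in T_0}1_F(y-t)=1_{\bar F}(\pi y)\quad\text{for almost every }y.\tag{9}$$
If $\pi y\notin\bar F$, both sides vanish. For almost every other $y$, there is a unique $s\in S$ with $y\in F+s$. Then $\pi y\in\bar F+\pi s$ and $\pi s\in\bar\Delta$, so (3) forces $\pi s=0$. This proves (9).

Since $U$ is nonzero and fibring, $\bar F$ is a rational self-affine tile of smaller dimension. By induction, it has a tiling set $\bar T\subset\bar M$ invariant under a finite-index subgroup $\bar\Gamma$.

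The finite group $M_U/L$ is the torsion subgroup of $M/L$, because $\bar M$ is torsion-free. In particular it is pure. A pure subgroup of bounded exponent is a direct summand [Fu, Theorem 27.5]. So there is a subgroup $H\subset M$ with
$$H\cap M_U=L,\qquad H+M_U=M.$$
It has index $[M_U:L]$ in $M$. Define
$$T=T_0+(H\cap\pi^{-1}\bar T).$$
For $u\in\bar T$ choose $h_u\in H$ with $\pi h_u=u$. Since $T_0+L=T_0$, the set $T$ is the disjoint union of the sets $T_0+h_u$. By (9),
$$\sum_{t\in T}1_F(y-t)=\sum_{u\in\bar T}1_{\bar F}(\pi y-u)=1$$
almost everywhere. Moreover, $T$ is invariant under the finite-index subgroup $H\cap\pi^{-1}\bar\Gamma$.

If $D$ is standard, then so is $\bar D$, because it has $a(\bar M)$ elements and meets every class of $\bar M/\bar A\bar M$. By induction we may take $\bar T=\bar\Gamma$. Also $L\subset T_0\subset\Delta\cap U=L$. Hence $T=H\cap\pi^{-1}\bar\Gamma$ is a subgroup. ∎

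## 7. Proof of Theorem C

**Part 1.** Irreducibility forces $U=V$, so every component is a point. It also shows that $M'$ spans $V$. As $M$ is finitely generated over $\mathbb Z[A]$, we get $cM\subset M'$ for some $c\ge1$, so $M'$ has finite index.

By Proposition 5.1 applied to powers of $A$, every $\tau$-periodic point of $X$ is trivial on $\Delta$. Since $0\in D$, the set $\Delta$ generates $M'$. For large $k$, all points of $\tau^kX$ are periodic, and therefore $A^kM'\subset L$.

Applying $A^k$ to the tiling $F+S$ shows that $T_k=D_k\oplus A^kS$ is a tiling set. We check that it is $L$-invariant. For $f\in I$, write
$$fm_k=\sum_rx^r\,(f_r\circ\tau^k),$$
where $r$ runs over representatives of $M/A^kM$ and each $f_r$ is a polynomial. Then $\|fm_{k+J}\|_0=\sum_r\|f_rm_J\|_0$, so every $f_r$ lies in $I$. Hence
$$(f*1_{T_k})(r+A^kz)=(f_r*1_S)(z)=0.$$
Taking $f=x^v-1$ with $v\in L$ gives the invariance.

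Since $D_k\subset T_k\subset D_k+A^kM'$, we conclude that $T_k=D_k+A^kM'$. Finally, $D\oplus AT_k=T_{k+1}\subset T_k$. Both are tiling sets, so they are equal.

**Part 2.** Either side of the equivalence implies $\mu(F)>0$; for standard $D$, use the last paragraph of this section with $R=M$.

Suppose $M$ is a tiling set. Applying $A$ shows that the translates $F+d+Az$, with $d\in D$ and $z\in M$, tile. So the digits are distinct modulo $AM$, and $D$ is standard.

Suppose also that a pair $(W,H)$ exists. Expansions in $\bar D_J$ are unique. So two elements of $D_J$ that are congruent modulo $W$ have corresponding digits in the same $W$-fibres, which gives $\Delta\cap W\subset H$. Thus the tiling set $S\subset\Delta$ is a proper subset of the tiling set $M$, which is impossible.

Conversely, suppose $D$ is standard and no pair exists. By Theorem B, each $U$-fibre lies in a coset of $L$, so $L=M_U$. The quotient system modulo $U$ is standard. It has no pair, because a pair for it would pull back to a pair for $D$. By induction on $n$, $\bar M$ is a tiling set for $\bar F$. The construction in Theorem A then gives $T=M$.

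*Example.* Let $A=\operatorname{diag}(3/2,3/2)$ and $D=\{(5i,0),(5i,1),(5i+1,2):i=0,1,2\}$. Then $D$ is standard and $M'=M=\mathbb Z[1/2]^2$. The pair $W=\mathbb Q\times0$, $H=5M_W$ shows that $M'$ is not a tiling set. So the lattice $M'$ used in [ST] can fail in the reducible case, although Theorem A supplies another one.

**Part 3.** Suppose $\mu(F)>0$, and let $\mathbf 1$ be the trivial character. Choose $y$ as in Lemma 3.1 with $p_y*1_S\equiv1$. For $f\in I$ we have $f(\mathbf 1)=f*p_y*1_S=0$, so $\mathbf 1\in X$.

Let $C(W,\chi)$ be a component containing $\mathbf 1$. Since $p_y(\mathbf 1)>0$, Lemma 3.1 and (F1) show that every $x^v-1$ vanishes on it. So $\{\mathbf 1\}$ is a component.

Apply Step 1 of Proposition 5.1 to this component. There is a $k$ such that, for $J\ge k$, the function $h_J(z)=|D_J\cap(z+A^JM)|$ is $A^kM$-periodic. Counting $D_J\cap(z+A^kM)$ in two ways gives $a^{J-k}h_J(z)=a^{J-k}h_k(z)$. So $h_J=h_k=:h$ for $J\ge k$. From $D_{J+k}=D_J\oplus A^JD_k$ we obtain, for every $J\ge1$,
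$$h(z)=\sum_{\substack{d\in D_J,\ u\in M\\ d+A^Ju=z}}h(u).\tag{10}$$
If $h(z)>0$, choose $d\in D_k\cap(z+A^kM)$. By (10), $h(z)=h(d+A^ku)\ge h(u)$ for every $u\in M$. So $h$ is constant on its support $R$, and (10) with $J=1$ says that $R=D\oplus AR$.

Conversely, suppose that such a set $R$ exists, without assuming $\mu(F)>0$. Iterating $R=D\oplus AR$ gives $|D_J|=a^J$. The sets $A^{-J}(D_J+\Omega)$ then have measure $\mu(\Omega)$, and they eventually lie in any given neighbourhood of $F$. Hence $\mu(F)\ge\mu(\Omega)>0$. ∎
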